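\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\bias}{\operatorname{bias}}

\title{On even cycles and the compactness conjecture\\ of Erd\H os and Simonovits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The compactness conjecture of Erd\H os and Simonovits predicts that a finite
family of graphs has, up to a constant factor, the same Tur\'an number as one
of its members. K\"uhn and Osthus proved it for the pairs $\{C_4,C_{2k}\}$, and
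a counterexample with many members was found recently. We show that the
conjecture fails already for two graphs, one of which is $C_4$. More generally,
for every $k\ge2$ we construct a connected bipartite graph $H$, of arbitrarily
large girth, such that for some $c>0$
\[
\ex(n,H)=\Omega\bigl(n^{1+1/k+c}\bigr)\qquad\text{and}\qquad
\ex(n,\{C_{2k},H\})=O\bigl(n^{1+1/k-c}\bigr).
\]
This gives two-graph counterexamples containing any one of $C_4$, $C_6$ and
$C_{10}$, the three even cycles for which the order of the Tur\'an number is known.

We deduce this from a general theorem about rooted trees. It also applies to
theta graphs and complete bipartite graphs, and it gives a counterexample at
every rational exponent between $1$ and $2$. The graph $H$ is obtained by
repeatedly pasting trees along hypergraphs of large girth in which every
two-coloring looks random.
\end{abstract}

\section{Introduction}

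We write $e(G)$ for the number of edges of a graph $G$. The Tur\'an number
$\ex(n,\F)$ of a family $\F$ is the largest value of $e(G)$ among the graphs
$G$ on $n$ vertices having no member of $\F$ as a subgraph. Bondy and
Simonovits \cite{BS} proved that $\ex(n,C_{2k})=O(n^{1+1/k})$. This order is
attained for $k=2,3,5$ \cite{Brown,ERS,Benson}, and Erd\H os conjectured that
it is attained for every $k$. Forbidding $C_4$ as well costs only a constant
factor. This was shown by Gy\H ori \cite{Gyori} for $k=3$, and in general it
follows from

\begin{thm}[K\"uhn and Osthus \cite{KO}]\label{thm:KO}
For $k\ge3$, in every bipartite graph without $C_{2k}$ one can keep a
$\frac1{k-1}$ fraction of the edges so that no $C_4$ remains.
\end{thm}

For $C_6$-free graphs that need not be bipartite, the best possible fractions
are known. One can keep $\frac12$ of the edges if the subgraph is to have girth
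at least five (F\"uredi, Naor and Verstra\"ete \cite{FNV}). One can keep
$\frac38$ if it is to be bipartite and $C_4$-free (Gy\H ori, Kensell and
Tompkins \cite{GKT}), and Gr\'osz, Methuku and Tompkins \cite{GMT} proved that
$\frac38$ is optimal. Behind this line of work stands the compactness
conjecture.

\begin{conj}[Erd\H os and Simonovits \cite{ES82}]\label{conj}
Every finite family $\F$ of graphs, none of which is a forest, has a member $F$
with $\ex(n,F)=O(\ex(n,\F))$.
\end{conj}

(Forests are excluded because of trivial examples such as a star together with
a matching.) Theorem \ref{thm:KO} proves the conjecture for the pairs
$\{C_4,C_{2k}\}$. Conlon, Mulrenin and Pohoata \cite{CMP} showed that the
analogue of Theorem \ref{thm:KO} fails for $C_8$-free subgraphs of
$C_{10}$-free graphs, although the pair $\{C_8,C_{10}\}$ does satisfy
Conjecture \ref{conj}. The conjecture itself was recently disproved by OpenAI
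\cite{OpenAI}. Their family consists of $C_4$, $C_6$ and a number of further
graphs, and the lower bounds for its members use special properties of
generalized quadrangles.

This leaves the setting of the positive results above, an even cycle together
with one other graph. We show that compactness fails there too, by a power of
$n$. Let $\theta_{k,t}$ be the union of $t$ internally disjoint paths of length
$k$ with the same two ends, so that $\theta_{k,2}=C_{2k}$.

\begin{thm}\label{thm:cycles}
For any integers $k,g\ge2$, there are a constant $c>0$ and a connected bipartite
graph $H$ of girth greater than $g$ such that
\[
\ex(n,H)=\Omega\bigl(n^{1+1/k+c}\bigr)\qquad\text{and}\qquad
\ex(n,\{C_{2k},H\})=O\bigl(n^{1+1/k-c}\bigr).
\]
The second bound also holds with $\theta_{k,t}$ in place of $C_{2k}$, for every
fixed $t\ge2$.
\end{thm}

Conlon \cite{Conlon} proved that $\ex(n,\theta_{k,t})=\Omega(n^{1+1/k})$ when
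$t$ is large in terms of $k$. Together with the lower bounds for $C_4$, $C_6$
and $C_{10}$, this gives what are, to our knowledge, the first counterexamples
with only two members.

\begin{cor}\label{cor:pairs}
For each $k\in\{2,3,5\}$, Conjecture \ref{conj} fails for a pair of the form
$\{C_{2k},H\}$. For every $g$, it also fails for a pair of connected bipartite
graphs which both have girth greater than $g$.
\end{cor}

In particular, the conclusion of K\"uhn and Osthus about $\{C_4,C_{2k}\}$ does
not extend to the pairs $\{C_4,H\}$, even if $H$ has very large girth. For
$k\notin\{2,3,5\}$, Theorem \ref{thm:cycles} gives a dichotomy: either
$\ex(n,C_{2k})=O(n^{1+1/k-c})$, contrary to the conjecture of Erd\H os, or
$\{C_{2k},H\}$ is a counterexample as well. We do not settle Conjecture
\ref{conj} for families consisting of cycles only.

The same failure occurs for complete bipartite graphs, and at every rational
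exponent.

\begin{thm}\label{thm:others}
For any integer $s\ge2$, there are $c>0$ and a connected bipartite graph $H$
such that $\ex(n,H)=\Omega(n^{2-1/s+c})$, while
$\ex(n,\{K_{s,t},H\})=O(n^{2-1/s-c})$ for every fixed $t$.

For any rational $\beta\in(1,2)$, there are $c>0$, a finite family $\F$ with
$\ex(n,\F)=\Theta(n^\beta)$, and a connected bipartite graph $H$, such that
$\ex(n,H)=\Omega(n^{\beta+c})$ and $\ex(n,\F\cup\{H\})=O(n^{\beta-c})$.
\end{thm}

Note that $\ex(n,K_{s,t})=\Omega(n^{2-1/s})$ for $t>(s-1)!$ \cite{ARS}, so each
of these graphs also belongs to a two-graph counterexample.

Both theorems come from one statement about trees. A \emph{rooted tree} is a
tree $T$ with $r\ge2$ distinguished vertices $u_1,\dots,u_r$, its \emph{roots},
and at least one other vertex. We put $\alpha(T)=(r-1)/e(T)$. An
\emph{embedding} is an injective homomorphism. We say that a family $\F$
\emph{controls} $T$ if there is a constant $C$ with the following property.
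Every $\F$-free graph with $n$ vertices and maximum degree $\Delta$ has a set
$\G$ of embeddings of $T$ such that
\begin{itemize}
\item for any prescribed images of the roots, at most $C$ members of $\G$ have
these images;
\item all but at most $Cn\Delta^{e(T)-1}$ embeddings of $T$ belong to $\G$.
\end{itemize}

\begin{thm}\label{thm:general}
Let $T$ be a rooted tree, let $\alpha=\alpha(T)$, and let $g\ge2$. There are
$c>0$ and a connected bipartite graph $H$ of girth greater than $g$ such that
\begin{enumerate}
\item[(i)] $\ex(n,H)=\Omega(n^{1+\alpha+c})$;
\item[(ii)] $\ex(n,\F\cup\{H\})=O(n^{1+\alpha-c})$ for every family $\F$ which
controls $T$.
\end{enumerate}
\end{thm}

The graph $H$ is built in layers. Each layer consists of copies of $T$ whose
roots lie in the previous layer. In an $\F$-free graph, a copy of $T$ is
essentially determined by its roots. So an embedding of $H$ is determined by its
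bottom layer, and finding one becomes a problem about a dense hypergraph. For
(i) we use a random graph whose vertices carry sign vectors, with similar
vectors slightly more likely to be joined. A layer can be embedded in this graph
only if its roots share a bias, and some of this bias is lost in every layer.

The plan of playing a layered graph against a random graph on sign vectors, and
following a potential from layer to layer, is taken from the counterexample to
Erd\H os's degeneracy conjecture in \cite{OpenAI}. That proof uses an entropy
potential; we use a quadratic one, which works for every rooted tree. The copies
of $T$ are placed along hypergraphs of large girth in which every coloring
looks random, as in Gr\'osz, Methuku and Tompkins \cite{GMT}.

\emph{The paper is organized as follows:} Section \ref{sec:paths} derives
Theorems \ref{thm:cycles} and \ref{thm:others} from Theorem \ref{thm:general}.
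Section \ref{sec:construction} contains the hypergraph lemma and the
construction of $H$. The two parts of Theorem \ref{thm:general} are proved in
Sections \ref{sec:lower} and \ref{sec:upper}.

\section{Paths in $\theta_{k,t}$-free graphs and proof of Theorems
\ref{thm:cycles} and \ref{thm:others}}\label{sec:paths}

The next lemma is in the spirit of Faudree and Simonovits \cite{FS}. We prove it
using the admissible and good paths of Conlon, Janzer and Lee \cite{CJL}.

\begin{lem}\label{lem:theta}
For $k,t\ge2$, the family $\{\theta_{k,t}\}$ controls the path of length $k$
rooted at its two ends.
\end{lem}

\begin{proof}
Let $G$ be $\theta_{k,t}$-free, with $n$ vertices and maximum degree $\Delta$.
Put $Q=kt$, so that $\theta_{k,t}$ has at most $Q$ vertices. Let $C_1=1$ and
$C_j=2kQC_{j-1}^2$. Every path of length $1$ is \emph{good}. A path of length
$j\ge2$ is \emph{admissible} if all of its shorter subpaths of positive length
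are good. An admissible path of length $j$ is \emph{good} if its ends are joined
by at most $C_j$ admissible paths of length $j$, and \emph{critical} otherwise.

Fix a vertex $x$ and $2\le j\le k$. We show that at most
$2QC_{j-1}\Delta^{j-1}$ critical paths of length $j$ start at $x$. Let $Y$ be
the set of their other ends. Each $y\in Y$ is joined to $x$ by more than $C_j$
of these paths. A given vertex other than $x$ and $y$ lies on at most
$kC_{j-1}^2$ of them, since it splits each into two good paths. Hence
\begin{equation}\label{eq:avoid}
\parbox{0.85\textwidth}{for every $y\in Y$ and every set $S$ of at most $Q$
vertices, some path of length $j$ from $x$ to $y$ has no internal vertex in
$S$.}
\end{equation}
If $j=k$, this forces $Y=\emptyset$, as $G$ is $\theta_{k,t}$-free. So let
$j<k$.

Let $D$ be the set of ordered pairs $(w,y)$ which form the last edge of one of
our critical paths, and let $W$ be the set of their first entries. Then
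$|W|\le\Delta^{j-1}$. Each pair in $D$ ends at most $C_{j-1}$ of the paths, so
$|D|\ge|Y|C_j/C_{j-1}\ge2Q|Y|$, and it suffices to show that $|D|\le2Q|W|$.

Suppose not. Then $|D|>Q(|W|+|Y|)$. Viewed as a bipartite graph on disjoint
copies of $W$ and $Y$, the set $D$ therefore has a nonempty subgraph of minimum
degree greater than $Q$. In this subgraph, start from a vertex of $W$ if $k-j$
is odd and from a vertex of $Y$ if $k-j$ is even. Greedily grow $t$ paths of
length $k-j$ from it, never repeating a vertex of $G$. These paths end in $Y$,
and they avoid $x$ because $x\notin W\cup Y$. By \eqref{eq:avoid}, we can join
their ends to $x$, one after another, by paths of length $j$ with new internal
vertices. This produces a $\theta_{k,t}$, a contradiction.

Every path which is not good contains a critical subpath. Choosing this subpath
first and then extending it, we see that only $O(n\Delta^{k-1})$ paths of length
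$k$ are not good. Any two vertices are joined by at most $C_k$ good paths of
length $k$, so these paths can serve as $\G$.
\end{proof}

\begin{proof}[\bfseries Proof of Theorems \ref{thm:cycles} and \ref{thm:others}]
The path in Lemma \ref{lem:theta} has $\alpha=1/k$, so Theorem \ref{thm:cycles}
follows from Theorem \ref{thm:general}. The star with $s$ leaves, rooted at its
leaves, has $\alpha=1-1/s$. It is controlled by $\{K_{s,t}\}$, with $\G$ the set
of all embeddings. This gives the first part of Theorem \ref{thm:others}.

For a rooted tree $T$, let $\mathcal T^p$ be the finite family of all unions of
$p$ distinct labeled copies of $T$ which agree on the roots. This family
controls $T$, again with $\G$ the set of all embeddings. Bukh and Conlon
\cite{BC} proved that for each rational $\beta\in(1,2)$ there are a rooted tree
$T$ with $1+\alpha(T)=\beta$ and an integer $p$ such that
$\ex(n,\mathcal T^p)=\Theta(n^\beta)$. Taking $\F=\mathcal T^p$ gives the second
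part.
\end{proof}

\section{A hypergraph lemma and pasting trees to produce $H$}
\label{sec:construction}

A Berge-cycle of length $l\ge2$ is a cyclic sequence in which $l$ distinct
vertices alternate with $l$ distinct hyperedges, each hyperedge containing the
two vertices next to it. Two copies of a repeated hyperedge count as distinct
hyperedges. A hypergraph has girth greater than $g$ if it has no Berge-cycle of
length at most $g$. The following lemma is a partite and connected version of
the hypergraph lemmas in \cite[Section 3]{GMT}.

\begin{lem}\label{lem:hypergraph}
Let $r,g\ge2$ and $b\ge1$ be integers, and let $\delta>0$. For some $N$ there
are disjoint sets $X_1,\dots,X_r$, each partitioned into $N$ blocks of size $b$,
and a set $B\subseteq X_1\times\dots\times X_r$, with the following properties.
\begin{enumerate}
\item[(a)] If every block is contracted to a point, then $B$ becomes a connected
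hypergraph of girth greater than $g$ on all $rN$ points.
\item[(b)] $rNb\le\delta|B|$ and $|B|+1\le e^{\delta|B|}$.
\item[(c)] For every coloring of $X_1\cup\dots\cup X_r$ by $\pm1$ and every
$\sigma\in\{\pm1\}^r$, the proportion of the tuples in $B$ with color sequence
$\sigma$ is within $\delta$ of $\prod_i\mu_i(\sigma_i)$. Here $\mu_i$ is the
distribution of the colors on $X_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K$ be a large integer depending on $r,b,\delta$, and let $N\to\infty$ with
$N\equiv1\pmod{r-1}$. Call the blocks of $X_i$ by the names
$X_{i,1},\dots,X_{i,N}$. Consider the hypergraph on the blocks with hyperedges
\begin{align*}
&(X_{1,a},X_{2,a},\dots,X_{r,a})&&\text{for }a=1,2,\dots,N,\\
&(X_{1,a},X_{2,a+1},\dots,X_{r,a+r-1})&&\text{for }a=1,r,2r-1,\dots,N-r+1.
\end{align*}
It is connected and has $(rN-1)/(r-1)\le2N$ hyperedges on $rN$ vertices, so it
has no Berge-cycle. Its maximum degree is $2$. For each of its hyperedges choose
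one tuple meeting the corresponding blocks, and call these the \emph{fixed}
tuples. In addition, choose $KN$ \emph{random} tuples from
$X_1\times\dots\times X_r$, uniformly and independently.

Fix a coloring and a sequence $\sigma$. By Hoeffding's inequality
\cite{Hoeffding}, the proportion of the random tuples colored $\sigma$ differs
from $\prod_i\mu_i(\sigma_i)$ by more than $\delta/2$ with probability at most
$2e^{-\delta^2KN/2}$. There are $2^{rNb+r}$ choices for the coloring and
$\sigma$. So for large $K$, with probability $1-o(1)$ none of these deviations
occurs.

After the contraction, every Berge-cycle of length at most $g$ uses some number
$i\ge1$ of random tuples. The rest of it consists of $i$ short walks along fixed
tuples, which can be chosen in $O(N^i)$ ways. A random tuple meets two given
blocks with probability at most $N^{-2}$. Thus the expected number of such
cycles is $O\bigl(\sum_{i\le g}N^i(KN)^iN^{-2i}\bigr)=O(1)$, and with probability
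$1-o(1)$ there are at most $N$ of them.

Delete a random tuple from each of these cycles, and let $B$ consist of the
remaining random tuples and all the fixed ones. Then (a) holds. Since
$|B|\ge(K-1)N$, (b) holds for large $K$ and $N$. Deleting at most $N$ tuples and
adding at most $2N$ changes each proportion by at most $3/(K-1)\le\delta/2$,
which gives (c).
\end{proof}

For the rest of the paper we fix a rooted tree $T$ with roots $u_1,\dots,u_r$
and with $\ell$ edges. Thus $\alpha=(r-1)/\ell\in(0,1)$, and $T$ has $\ell+1-r$
non-root vertices. We fix one of these, denote it by $z$, and call it the
\emph{tip}.

Given $\delta>0$ and $g\ge2$, we define graphs $H_j$ and sets
$L_j\subseteq V(H_j)$. The graph $H_0$ is a single vertex, and $L_0=V(H_0)$. For
$j\ge1$, apply Lemma \ref{lem:hypergraph} with $b=|L_{j-1}|$, obtaining $N=N_j$
and $B=B_j$. Take $rN_j$ disjoint copies of $H_{j-1}$, and identify their sets
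$L_{j-1}$ with the blocks of $X_1,\dots,X_r$. For every $(x_1,\dots,x_r)\in B_j$,
add a copy of $T$ in which $u_i=x_i$ for each $i$ and all other vertices are
new. We call these copies of $T$ the \emph{cells of level $j$}. The resulting
graph is $H_j$, and $L_j$ is the set of tips of its cells of level $j$. The
vertices of the copies of $H_0$ are the \emph{base vertices}. By (a), two cells
share at most one vertex, so the cells are edge-disjoint.

We also need the trees $T_j$ obtained by using a single cell at each step. The
tree $T_0$ is one vertex, which is its base vertex and its tip. The tree $T_j$
consists of $r$ disjoint copies of $T_{j-1}$ and one cell whose $i$-th root is
the tip of the $i$-th copy. The tip of this cell is the tip of $T_j$. By
induction, there is a homomorphism $\pi:H_j\to T_j$ which maps $L_j$ to the tip.
It sends the copies of $H_{j-1}$ that meet $X_i$ to the $i$-th copy of
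$T_{j-1}$, and every cell of level $j$ to the last cell of $T_j$.

\begin{lem}\label{lem:girth}
The graph $H_j$ is connected and bipartite, and its girth is greater than $g$.
\end{lem}

\begin{proof}
It is bipartite because it has a homomorphism to a tree, and it is connected by
(a) and induction. Suppose it has a cycle of length at most $g$. By induction,
this cycle does not lie in a copy of $H_{j-1}$. Contracting these copies turns
it into a closed trail with at least one edge, lying in the union of at most $g$
cells. Each cell is still a tree, and by (a) the corresponding hyperedges
contain no Berge-cycle. So this union is a forest, a contradiction.
\end{proof}

The graph in Theorem \ref{thm:general} will be $H=H_h$. In Section
\ref{sec:lower} we choose $\delta$ and $h$ depending only on $T$. In Section
\ref{sec:upper} we assume that $g\ge2|V(T_h)|$, which we may do by increasing
$g$.

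\section{Dense $H$-free graphs -- Proof of Theorem \ref{thm:general}(i)}
\label{sec:lower}

We begin with an estimate for one cell. Let $0<\rho<1$, let
$(\omega_v)_{v\in V(T)}$ be independent uniform signs, and put
\[
w(\omega)=\prod_{uv\in E(T)}(1+\rho\,\omega_u\omega_v).
\]
For $\sigma\in\{\pm1\}^r$, we write $\E(\,\cdot\mid\sigma)$ for the expectation
conditioned on $\omega_{u_i}=\sigma_i$ for all $i$. For $\tau\in[-1,1]$, define
\[
\Lambda(\sigma,\tau)=\log\E\bigl(w(\omega)\,e^{\tau(\omega_z-\tau)}\bigm|\sigma\bigr).
\]
For $y\in[-1,1]^r$, let $|y|$ be its Euclidean norm, and let $\E_y$ be the
expectation over independent signs $\sigma_1,\dots,\sigma_r$ with means
$y_1,\dots,y_r$.

\begin{lem}\label{lem:cell}
For every sufficiently small $\rho>0$ there is $\lambda>0$ such that, for all
$\sigma$, $\tau$ and $y$, we have $|\Lambda(\sigma,\tau)|\le3$ and
\[
\E_y\Lambda(\sigma,\tau)\le-\lambda+\frac14\left(\frac{|y|^2}{r}-\tau^2\right).
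\]
\end{lem}

\begin{proof}
Let $A(\sigma)=\E(w\mid\sigma)$ and
$\kappa(\sigma)=\E(w\,\omega_z\mid\sigma)/A(\sigma)$. Then
\begin{equation}\label{eq:Lambda}
\Lambda(\sigma,\tau)=\log A(\sigma)+\log\bigl(\cosh\tau+\kappa(\sigma)\sinh\tau\bigr)-\tau^2 .
\end{equation}
Both $\log A$ and $\kappa$ tend to $0$ as $\rho\to0$. Take $\rho$ so small that
\[
2^r\max|\log A|\le\frac1{8r}\qquad\text{and}\qquad
2^r\max|\kappa|\le\frac1{\sqrt{8r}}.
\]
Then each of the three terms in \eqref{eq:Lambda} has absolute value at most $1$.

Since $T$ is a tree, expanding the product $w$ shows that $\E_0A=1$ and
$\E_0(\sigma_1\sigma_2A)=\rho^{\operatorname{dist}(u_1,u_2)}\ne0$. So $A$ is not
constant, and by Jensen's inequality
\[
\lambda:=-\E_0\log A>0 .
\]
Any function $f$ on $\{\pm1\}^r$ is a multilinear polynomial with coefficients
of absolute value at most $\max|f|$, and $\E_yf$ is the value of this polynomial
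at $y$. As $w(-\omega)=w(\omega)$, the function $\log A$ is even and $\kappa$ is
odd. So $\log A$ has no linear terms and $\kappa$ has no constant term, whence
\[
\E_y\log A\le-\lambda+\frac{|y|^2}{8r}\qquad\text{and}\qquad
|\E_y\kappa|\le\frac{|y|}{\sqrt{8r}}.
\]
The middle term of \eqref{eq:Lambda} is at most
$\tau^2/2+\kappa(\sigma)\tanh\tau$. Therefore
\[
\E_y\Lambda(\sigma,\tau)
\le-\lambda+\frac{|y|^2}{8r}+\frac{|\tau||y|}{\sqrt{8r}}-\frac{\tau^2}2
\le-\lambda+\frac{|y|^2}{4r}-\frac{\tau^2}4 .\qedhere
\]
\end{proof}

\begin{proof}[\bfseries Proof of Theorem \ref{thm:general}(i)]
Fix $\rho\le(1-\alpha)/4$ and $\lambda$ as in Lemma \ref{lem:cell}, and put
\[
\delta=\frac{\lambda}{2^{r+5}},\qquad
h=\left\lfloor\frac1{2\lambda}\right\rfloor+1,\qquad
\gamma=\min\left\{\frac{\lambda}{8\ell},\frac{1-\alpha}4\right\}.
\]
Let $n$ be large, let $m=\lceil\log n\rceil$ (the natural logarithm), and let
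$p=n^{\alpha-1+\gamma}$. Then
\begin{equation}\label{eq:count}
n\le e^m\qquad\text{and}\qquad n^{\ell+1-r}p^\ell=n^{\gamma\ell}\le e^{\lambda m/8}.
\end{equation}

We define a random graph $G$ on $\{1,\dots,n\}$. Give each vertex $v$ an
independent uniform label $\xi_v\in\{\pm1\}^m$. Given the labels, make each pair
$uv$ an edge independently with probability
\[
p\prod_{a=1}^m\bigl(1+\rho\,\xi_u(a)\xi_v(a)\bigr).
\]
This number is at most $pe^{\rho m}=O(n^{-(1-\alpha)/2})$, so it is less than
$1$. For any fixed $\xi_u$, its average over $\xi_v$ is $p$. Hence the events
$uv\in E(G)$ have probability $p$ and are pairwise independent. By Chebyshev's
inequality, $e(G)\ge\frac14n^{1+\alpha+\gamma}$ with probability $1-o(1)$. It
remains to show that $G$ is $H_h$-free with probability $1-o(1)$.

For a nonempty set $S$ of vertices of $G$, let
\[
\bias(S)=\frac1m\sum_{a=1}^m\left(\frac1{|S|}\sum_{v\in S}\xi_v(a)\right)^2\in[0,1].
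\]

\begin{claim}\label{claim:bias}
Let $1\le j\le h$, let $X_1,\dots,X_r$ be the sets used in the definition of
$H_j$, and let $J$ be the union of the cells of level $j$ in $H_j$. With
probability $1-o(1)$, every embedding $\phi$ of $J$ in $G$ satisfies
\[
\bias(\phi(L_j))\le\frac1r\sum_{i=1}^r\bias(\phi(X_i))-2\lambda .
\]
\end{claim}

\begin{proof}
Let $M=|B_j|=|L_j|$. Fix an injection $\phi:V(J)\to V(G)$, and condition on the
labels of $\phi(X_1\cup\dots\cup X_r)$. For each coordinate $a$, let
$y(a)\in[-1,1]^r$ be the vector whose $i$-th entry is the mean of $\xi_v(a)$
over $\phi(X_i)$. The mean label of $\phi(L_j)$ has $(M+1)^m$ possible values.
Fix one such value $(\tau_1,\dots,\tau_m)$ for which the claimed inequality
would fail, that is,
\begin{equation}\label{eq:violate}
\frac1m\sum_{a=1}^m\left(\frac{|y(a)|^2}r-\tau_a^2\right)<2\lambda .
\end{equation}
Let $P$ be the conditional probability that $\phi$ is an embedding and that
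$\phi(L_j)$ has this mean label. On this event,
\[
\prod_{v\in\phi(L_j)}\ \prod_{a=1}^me^{\tau_a(\xi_v(a)-\tau_a)}=1 .
\]
So $P$ is at most the conditional expectation of this product times the
indicator that $\phi$ is an embedding. The cells are edge-disjoint, and the
coordinates of the labels of their non-root vertices are independent. Thus the
expectation factorizes, and
\[
P\le p^{\ell M}\exp\left(\sum_{a=1}^m\ \sum_{(x_1,\dots,x_r)\in B_j}
\Lambda\Bigl(\bigl(\xi_{\phi(x_1)}(a),\dots,\xi_{\phi(x_r)}(a)\bigr),\tau_a\Bigr)\right).
\]
For each $a$, apply Lemma \ref{lem:hypergraph}(c) to the coloring
$x\mapsto\xi_{\phi(x)}(a)$. Since $|\Lambda|\le3$ and
$3\cdot2^r\delta\le\lambda/8$, the inner sum is at most
$M\bigl(\E_{y(a)}\Lambda(\sigma,\tau_a)+\lambda/8\bigr)$. By Lemma
\ref{lem:cell} and \eqref{eq:violate},
\[
P\le p^{\ell M}\exp\left(Mm\left(-\lambda+\frac\lambda2+\frac\lambda8\right)\right)
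=p^{\ell M}e^{-3\lambda Mm/8}.
\]
By Lemma \ref{lem:hypergraph}(b), there are at most $e^{\delta Mm}$ choices for
$(\tau_1,\dots,\tau_m)$, and at most $n^{\delta M+(\ell+1-r)M}$ choices for
$\phi$. Using \eqref{eq:count}, the probability that the claim fails is at most
\[
\exp\left(Mm\left(2\delta+\frac\lambda8-\frac{3\lambda}8\right)\right)
\le e^{-\lambda Mm/8}=o(1).\qedhere
\]
\end{proof}

Suppose that the conclusion of Claim \ref{claim:bias} holds for all $j\le h$. We
show by induction that every embedding $\phi$ of $H_j$ in $G$ satisfies
\[
\bias(\phi(L_j))\le1-2\lambda j .
\]
This is clear for $j=0$. For $j\ge1$, the induction hypothesis applies to each
copy of $H_{j-1}$, so the image of each block has bias at most
$1-2\lambda(j-1)$. The mean label of $\phi(X_i)$ is the average of the mean
labels of its blocks. By convexity, $\bias(\phi(X_i))\le1-2\lambda(j-1)$, and
Claim \ref{claim:bias} completes the induction step. Since $1-2\lambda h<0$,
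there is no embedding of $H_h$ in $G$. Hence
$\ex(n,H_h)\ge\frac14n^{1+\alpha+\gamma}$ for all large $n$.
\end{proof}

\section{Finding $H$ in $\F$-free graphs -- Proof of Theorem
\ref{thm:general}(ii)}\label{sec:upper}

We use the regularization lemma of Erd\H os and Simonovits \cite{ES70}, in the
form given by Jiang and Seiver \cite{JS}.

\begin{prop}[\cite{ES70,JS}]\label{prop:regular}
For every $0<a<1$ there are $K,\zeta>0$ with the following property. If $n_0$ is
large, then every graph with $n_0$ vertices and at least $n_0^{1+a}$ edges has a
subgraph with $n\ge n_0^{\zeta}$ vertices and at least $\frac25n^{1+a}$ edges
whose maximum degree is at most $K$ times its minimum degree.
\end{prop}

We also use the counting form of a theorem of Erd\H os \cite{Erdos} on complete
partite hypergraphs.

\begin{prop}\label{prop:box}
Let $|V|=n$, and let $\mathcal E\subseteq V^q$ have size $\eta n^q$. Then at
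least $\eta^{s^q}n^{qs}$ arrays $(v_{i,j})\in V^{q\times s}$ satisfy
$(v_{1,j_1},\dots,v_{q,j_q})\in\mathcal E$ for all
$j_1,\dots,j_q\in\{1,\dots,s\}$.
\end{prop}

\begin{proof}
Start with a uniformly random point of $V^q$. Replace its coordinates, one at a
time, by $s$ independent copies. By Jensen's inequality, the probability that
all the resulting $q$-tuples lie in $\mathcal E$ is, after each step, at least
the $s$-th power of what it was before.
\end{proof}

\begin{proof}[\bfseries Proof of Theorem \ref{thm:general}(ii)]
Let $H=H_h$, and recall that $g\ge2|V(T_h)|$. The tree $T_h$ has $q=r^h$ base
vertices, $(q-1)/(r-1)$ cells, and $f=(q-1)/\alpha$ edges. Each base vertex of
$T_h$ is the image under $\pi$ of exactly $s=N_1\cdots N_h$ base vertices of
$H$. Put
\[
\varepsilon=\frac{\alpha^2}{4qs^q}.
\]
Let $\F$ control $T$, with constant $C\ge1$. We show that every sufficiently
large $\F$-free graph with $n_0$ vertices and at least
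$n_0^{1+\alpha-\varepsilon}$ edges contains $H$. Together with Lemma
\ref{lem:girth} and Section \ref{sec:lower}, this proves Theorem
\ref{thm:general} with $c=\min\{\gamma,\varepsilon\}$.

By Proposition \ref{prop:regular}, we may work in an $\F$-free graph $G$ with
$n\to\infty$ vertices, minimum degree $d=\Omega(n^{\alpha-\varepsilon})$ and
maximum degree $\Delta\le Kd$. Let $\G$ be the set of embeddings of $T$ given by
the definition of control. For every $r$-tuple of vertices which is the image of
the roots under some member of $\G$, \emph{choose} one such member, uniformly
and independently at random. Call a homomorphism from $T_h$, from $H$, or from a
union of their cells and base vertices, to $G$ \emph{canonical} if its
restriction to every cell is a chosen embedding. By induction on the level, a
canonical homomorphism of $T_h$ or of $H$ is determined by its values on the
base vertices. Let $\mathcal E\subseteq V(G)^q$ be the set of those maps on the
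base vertices of $T_h$ which extend to a canonical homomorphism, and write
$|\mathcal E|=\eta n^q$.

\begin{claim}\label{claim:dense}
We have $\Delta^{1/\alpha}=O(n)$, and the choices can be made so that
$\eta=\Omega(n^{-\varepsilon q/\alpha})$.
\end{claim}

\begin{proof}
There are at least $n(d-|V(T_h)|)^f$ embeddings of $T_h$ in $G$. At most
$Cn\Delta^{\ell-1}\Delta^{f-\ell}=O(nd^{f-1})$ of them restrict to an embedding
outside $\G$ on a given cell. So at least $\frac12nd^f$ embeddings restrict to a
member of $\G$ on every cell. In such an embedding, different cells have
different tuples of roots, so it is canonical with probability at least
$C^{-q}$. Distinct canonical embeddings give distinct elements of $\mathcal E$.
Hence, for some outcome of the choices,
\[
1\ge\eta\ge\frac{nd^f}{2C^qn^q}=\frac1{2C^q}\left(\frac{d^{1/\alpha}}n\right)^{q-1}.
\]
Both statements follow, since $q\ge2$, $\Delta\le Kd$ and
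$d=\Omega(n^{\alpha-\varepsilon})$.
\end{proof}

Fix such choices. For each vertex $x$ of $H$ we define a subgraph $S_x$. If $x$
is a base vertex, then $S_x$ is the vertex $x$ alone. Otherwise $x$ is a
non-root vertex of exactly one cell. If this cell has roots $x_1,\dots,x_r$,
then $S_x$ is the union of the cell with $S_{x_1},\dots,S_{x_r}$. The map $\pi$
sends $S_x$ isomorphically onto a subtree of $T_h$. In particular, $S_x$ is a
tree with at most $|V(T_h)|$ vertices. The value of a canonical homomorphism of
$S_x$ at $x$ is determined by its values on the base vertices of $S_x$.

A \emph{transversal} is a set of $q$ base vertices of $H$ with distinct images
under $\pi$. Consider a map $\psi$ from the base vertices of $H$ to $V(G)$ which
sends every transversal to an element of $\mathcal E$. The base vertices of each
$S_x$ lie in a transversal, so $\psi$ extends to a canonical homomorphism of
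$S_x$. These extensions agree wherever they overlap, because $y\in V(S_x)$
implies $S_y\subseteq S_x$. Every cell lies in some $S_x$, so together they form
a canonical homomorphism of $H$. By Proposition \ref{prop:box} and Claim
\ref{claim:dense}, the number of canonical homomorphisms of $H$ is at least
\begin{equation}\label{eq:many}
\eta^{s^q}n^{qs}=\Omega\bigl(n^{qs-\alpha/4}\bigr).
\end{equation}

\begin{claim}\label{claim:injective}
Only $O(n^{qs}/\Delta)$ canonical homomorphisms of $H$ are not injective.
\end{claim}

\begin{proof}
Fix distinct vertices $x$ and $y$ of $H$, and let $F=S_x\cup S_y$. This graph
has at most $2|V(T_h)|\le g$ vertices, so it is a forest by Lemma
\ref{lem:girth}. Suppose that it has $b$ base vertices and $\nu$ components.
Each of its cells contributes $\ell$ edges and $\ell+1-r$ further vertices. So
$F$ has $(b-\nu)/(r-1)$ cells and $(b-\nu)/\alpha$ edges.

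We count the homomorphisms $F\to G$ which identify $x$ and $y$ by placing the
vertices one at a time. The first vertex of each component has $n$ possible
images. Every other vertex is placed after one of its neighbors and has at most
$\Delta$ possible images. However, the later of $x$ and $y$ has at most one. By
Claim \ref{claim:dense}, the number of these homomorphisms is at most
\[
n^\nu\Delta^{(b-\nu)/\alpha}/\Delta=O(n^b/\Delta).
\]
A canonical homomorphism of $H$ is determined by its restriction to $F$ and the
images of the other $qs-b$ base vertices. Summing over the pairs $x,y$ proves
the claim.
\end{proof}

Since $\Delta=\Omega(n^{\alpha-\varepsilon})$ and $\alpha-\varepsilon>\alpha/4$,
comparing Claim \ref{claim:injective} with \eqref{eq:many} shows that some
canonical homomorphism of $H$ is injective. So $G$ contains $H$, as required.
\end{proof}

\end{document}
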